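\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,enumitem}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{ques}[thm]{Question}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Emb}{Emb}
\DeclareMathOperator{\Int}{int}

\title{Non-isotopic Symplectic Balls in Convex Domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the space of symplectic embeddings of a ball into a convex domain can be disconnected in every dimension $2n\ge 6$. The domain can be taken smooth, strongly convex and arbitrarily $C^1$-close to a round ball, and the number of components can be arbitrarily large. Moreover, some of the balls that we construct cannot be enlarged to the size of other balls in the same domain.
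\end{abstract}

\maketitle

\section{Introduction and main results}\label{sec-int}

Gromov's non-squeezing theorem~\cite{Gr} restricts the size of a symplectic ball in a given domain, and the camel theorem~\cite{EG,MT,Vi} restricts the way in which such a ball can move: it cannot pass through a small hole in a wall. In this paper we study whether the second phenomenon can occur in a convex domain, where there is no wall in sight. More precisely, endow $\C^n$ with the standard symplectic form $\omega_0$ and set
\[
B(c)=B^{2n}(c):=\{z\in\C^n \mid \pi|z|^2\le c\}.
\]
For a compact domain $X\subset\C^n$, let $\Emb(B(c),X)$ be the space of symplectic embeddings of $B(c)$ into the interior of $X$, with the $C^\infty$-topology.

\begin{ques}\label{ques}
Let $X\subset\C^n$ be a convex body. Is $\Emb(B(c),X)$ connected whenever it is non-empty?
\end{ques}

This is the convex case of the isotopy problem for symplectic balls (see~\cite{Sc} for a survey of embedding problems). The known positive answers beyond the plane are four-dimensional. McDuff proved connectedness when $X$ is a ball~\cite{Mc91} or an ellipsoid~\cite{Mc09}, and Cristofaro-Gardiner~\cite[Proposition 1.5]{CG} extended this to all convex toric domains in $\C^2$. Non-isotopic embeddings into convex targets were found by Floer, Hofer and Wysocki~\cite{FHW}, by Hind~\cite{Hi}, and by Gutt and Usher~\cite{GU}, but their sources are polydisks or other toric domains that are not balls. For embeddings of ellipsoids, Chaidez and Munteanu~\cite{CM} detected homology of positive degree. We have not found in the literature a convex body, of any dimension, for which the answer to Question~\ref{ques} is negative.

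Our first result answers Question~\ref{ques} in every dimension $2n\ge6$. We call a convex body \emph{strongly convex} if its boundary is smooth and has positive definite second fundamental form.

\begin{thm}\label{thm-components}
Let $n\ge3$ and $k\ge1$. There exist a strongly convex body $X\subset\C^n$ and $c_0<1$ such that $\Emb(B(c),X)$ has at least $2^k$ path components for every $c\in(c_0,1)$. The boundary of $X$ can be taken arbitrarily $C^1$-close to that of $B(1)$.
\end{thm}

These components do not come from reparametrizing the ball. Indeed, our main result distinguishes the complements of the images.

\begin{thm}\label{thm-main}
Let $n\ge3$ and $k\ge1$. There exist a strongly convex body $X\subset\C^n$, with boundary arbitrarily $C^1$-close to that of $B(1)$, and $c_0<1$ with the following property. For every $c\in(c_0,1)$ there are embeddings $e_S\in\Emb(B(c),X)$, indexed by the subsets $S\subset\{1,\dots,k\}$ and with images $B_S$, such that:
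\begin{enumerate}[label=(\alph*)]
\item If $S\ne S'$, then there is no symplectomorphism $X\smallsetminus B_S\to X\smallsetminus B_{S'}$ that is the identity near $\partial X$.
\item The embedding $e_S$ extends to an element of $\Emb(B(c'),X)$ for some $c'>1$ if and only if $S=\emptyset$.
\end{enumerate}
\end{thm}

\begin{proof}[{\bf Proof of Theorem~\ref{thm-components}}]
A path in $\Emb(B(c),X)$ from $e_S$ to $e_{S'}$ extends to a Hamiltonian isotopy with compact support in $\Int X$. Its time-one map takes $B_S$ to $B_{S'}$, so $S=S'$ by Theorem~\ref{thm-main}(a).
\end{proof}

Part (b) shows, in addition, that for $S\neq\emptyset$ no symplectomorphism of $\Int X$ takes $e_\emptyset$ to $e_S$, whatever its behavior near the boundary.

We now describe the proof of Theorem~\ref{thm-main} for $k=1$. In action-angle coordinates for the circle action with weights $(2,3,1,\dots,1)$, the ball is the region below the graph of a quadratic form. We modify this graph so as to create a closed characteristic $\alpha\subset\partial X$ of action $2$. Near $\alpha$, the function defining $X$ involves a convex potential that is quadratic at a very small scale and almost constant at larger scales. One of our balls comes very close to $\alpha$ and is held in place by the small scale. The other uses the flatness at larger scales to stay away from $\alpha$. To tell them apart, we collapse $\alpha$ to a point and blow up the first ball. The resulting manifold contains a rigid holomorphic sphere of area $2-2c$, which survives deformations of the almost complex structure. No such sphere can exist for a ball that stays away from $\alpha$.

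Several ingredients have precedents. Domains below the graph of a Hamiltonian are used in~\cite{ABHS,Ed}, and an even Hamiltonian in a rotating frame is used in~\cite{Ell} to produce an orbit of period two on a convex hypersurface. The collapse of $\alpha$ is a local form of Lerman's symplectic cut~\cite{Le} (cf.~Gay's handles~\cite{Ga}), and the study of balls through curves in the blow-up is due to McDuff and Polterovich~\cite{Mc91,MP}.

Our construction needs a third complex coordinate, and it leaves Question~\ref{ques} open for $n=2$. It also does not address the case in which $X$ is itself a ball.

\medskip
\noindent{\bf Structure of the paper:}
In Section~\ref{sec-model} we solve a model problem for functions on $\C^{n-1}$. In Section~\ref{sec-domain} we use it to construct the body $X$ and the embeddings $e_S$. Section~\ref{sec-proof} contains the holomorphic curve argument and the proof of Theorem~\ref{thm-main}.

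\section{A model in the reduced space}\label{sec-model}

Throughout the paper $n\ge3$. We write $x=(y,w)\in\C\times\C^{n-2}$ and set
\[
x_0:=(1,0),\qquad P(x):=\pi|y|^2-\pi|w|^2 .
\]
We call a diffeomorphism of $\C^{n-1}$ \emph{admissible} if it is the time-one map of a time-dependent Hamiltonian that is even in $x$ and compactly supported in $\{|x|<9\}$. Admissible maps are odd and form a group. The aim of this section is to prove the following result.

\begin{prop}\label{prop-model}
There exist constants $0<\kappa\le1\le C_0$ and a smooth even function $F:\C^{n-1}\to\R$, depending on $w$ only through $|w|$, such that:
\begin{enumerate}[label=(\alph*)]
\item The function $h:=F-P-C_0$ has compact support, and its Hessian satisfies $D^2h<4\pi\,\mathrm{Id}$.
\item $F(y,0)\ge0$ for all $y$, $F(x_0)=0$, and near $x_0$
\[
F(x)\le \tfrac{5\pi}{2}|y-1|^2-\tfrac{\pi}{5}|w|^2 .
\]
\item For every $\delta>0$ there is an admissible $\Phi_\delta$ with $F\circ\Phi_\delta\ge P-\delta$, whose Hamiltonian depends on $w$ only through $|w|$.
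\item There is an admissible $\Xi$ with $F\circ\Xi\ge P+\kappa$.
\end{enumerate}
\end{prop}

We compare $P$ and $F$ through the auxiliary function
\[
Q(x):=\tfrac{9\pi}{4}d(y)^2-\tfrac{\pi}{2}|w|^2,\qquad d(y):=\min\{|y-1|,|y+1|\}.
\]

\begin{lem}\label{lem-finger}
For every $\delta>0$ there is an admissible $\Phi_\delta$, whose Hamiltonian depends on $w$ only through $|w|$, such that
\begin{equation}\label{eq-Phi}
Q\circ\Phi_\delta\ge P-\delta,\qquad P\circ\Phi_\delta\ge P-16\pi .
\end{equation}
\end{lem}

\begin{proof}
We first work in the $y$-plane. Let $\Delta:=\{|y|<4\}$. For $t>0$, the set $A_t:=\{\frac{9\pi}{4}d^2\le t\}$ is a union of two disks and has area at most $8t/9$. It is contained in $\Delta$ if $t\le16\pi$. Choose $N$ with $16\pi/N\le\delta$, and set $t_m:=16\pi m/N$. Taking thin neighborhoods of the sets $A_{t_m}\cup[-1,1]$, we obtain smooth closed disks $\Delta_1,\dots,\Delta_N\subset\Delta$ such that
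\[
\Delta_m=-\Delta_m,\qquad A_{t_m}\subset\Delta_m,\qquad a_m:=\mathrm{area}(\Delta_m)<t_m,
\]
and each disk lies in the interior of the next one.

On $(\Delta\smallsetminus\{0\})/\pm1$, the curves $\partial\Delta_m$ and the circles $\{\pi|y|^2=a_m\}$ give two systems of disjoint essential circles that cut out the same areas. By Moser's argument, they are related by a compactly supported area-preserving isotopy. Its lift is generated by even Hamiltonians $f_s$ that are compactly supported in $\Delta$ and constant near $0$. The time-one map $\phi$ takes $\{\pi|y|^2\le a_m\}$ to $\Delta_m$. We claim that
\begin{equation}\label{eq-phi}
\tfrac{9\pi}{4}d(\phi(y))^2\ge\pi|y|^2-\delta\qquad\text{for all }y\in\C.
\end{equation}
This is trivial if $\pi|y|^2\le t_1$. If $t_m\le\pi|y|^2\le t_{m+1}$ with $1\le m<N$, it holds because $\phi(y)\notin A_{t_m}$. If $|y|\ge4$, then $\phi(y)=y$ and $\frac32d(y)\ge\frac32(|y|-1)\ge|y|$.

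Let $\chi$ be a smooth function equal to $1$ on $[0,6]$ and to $0$ on $[7,\infty)$, and let $\Phi_\delta$ be generated by $\chi(|w|)f_s(y)$. This map preserves $|w|$ and is the identity where $y\notin\Delta$, which gives the second inequality in \eqref{eq-Phi}. The first one follows from \eqref{eq-phi} if $|w|\le6$ or $y\notin\Delta$. In the remaining case,
\[
Q(\Phi_\delta(x))\ge-\tfrac\pi2|w|^2\ge16\pi-\pi|w|^2\ge P(x).\qedhere
\]
\end{proof}

Next, for $r\ge0$ we consider the potential
\[
g_r(w):=3\pi r\Bigl(\sqrt{r^2+|w|^2}-r\Bigr).
\]
If $r>0$, then $g_r$ is smooth and has positive definite Hessian. Moreover,
\begin{equation}\label{eq-g}
\begin{gathered}
0\le g_r(w)\le3\pi r|w|,\qquad g_r(w)<\tfrac{3\pi}{2}|w|^2\ \text{ if }w\ne0,\\
g_r(w)\ge\tfrac{6\pi}{5}|w|^2\ \text{ if }|w|\le r,
\end{gathered}
\end{equation}
as one sees by writing $g_r(w)=3\pi r|w|^2/(\sqrt{r^2+|w|^2}+r)$. We set
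\[
G_r^\pm(x):=\tfrac{5\pi}{2}|y\mp1|^2+\pi|w|^2-g_r(w),\qquad G_r:=\min\{G_r^+,G_r^-\}.
\]
By \eqref{eq-g}, the function
\begin{equation}\label{eq-GQ}
G_r-Q=\tfrac\pi4d(y)^2+\tfrac{3\pi}{2}|w|^2-g_r(w)
\end{equation}
is non-negative and proper, and it vanishes only at $\pm x_0$. The next lemma, which is where we need $n\ge3$, removes these two zeros when $r$ is small.

\begin{lem}\label{lem-shift}
There exist an admissible $\Psi$ and $\kappa,r\in(0,1]$ such that
\begin{equation}\label{eq-Psi}
G_r\circ\Psi\ge Q+3\kappa,\qquad P\circ\Psi\ge P-1 .
\end{equation}
\end{lem}

\begin{proof}
Fix a unit vector $e\in\C^{n-2}$. Choose an even Hamiltonian, compactly supported in $\{|x|<2\}$, whose vector field equals $\pm(0,e)$ on the ball of radius $1/2$ about $\pm x_0$. Let $\Psi$ be its flow at a small time $s>0$. If $|x\mp x_0|\le1/4$, then
\[
G_0(\Psi(x))-Q(x)\ge\pi|w\pm se|^2+\tfrac\pi2|w|^2\ge\tfrac\pi3s^2 .
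\]
At all other points $G_0-Q\ge\pi/64$. Since $G_0\circ\Psi-G_0$ and $P\circ\Psi-P$ tend to zero uniformly as $s\to0$, we may fix $s$ and $\kappa\in(0,1]$ so that $G_0\circ\Psi\ge Q+4\kappa$ and $P\circ\Psi\ge P-1$.

Set $r:=\kappa/6\pi$. The set $\{|w|\le2\}$ is invariant under $\Psi$, and $g_r\le\kappa$ on it, so \eqref{eq-Psi} holds there. If $|w|>2$, then $\Psi(x)=x$ and, by \eqref{eq-g} and \eqref{eq-GQ}, $G_r-Q\ge3\pi|w|(1-r)\ge3\kappa$.
\end{proof}

\begin{proof}[{\bf Proof of Proposition~\ref{prop-model}}]
Fix $\Psi,\kappa,r$ as in Lemma~\ref{lem-shift} and set $C_0:=16\pi+3$. Let $\theta$ be a smooth even probability density supported in $[-\nu,\nu]$, where $0<\nu\le\kappa$. We define $F$ as a regularized minimum (cf.~\cite[Lemma I.5.18]{De}):
\[
F:=\int_{\R^3}\min\{G_r^++t_1,\;G_r^-+t_2,\;P+C_0+t_3\}\,\theta(t_1)\theta(t_2)\theta(t_3)\,dt .
\]
This function is smooth and even, depends on $w$ only through $|w|$, and differs from $\min\{G_r,P+C_0\}$ by at most $\nu$. It equals one of $G_r^+,G_r^-,P+C_0$ wherever that function is smaller than the other two by at least $2\nu$.

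(a) Since $G_r^\pm-P$ tends to $+\infty$ at infinity, $h$ has compact support. The function $2\pi|x|^2+P-F$ is the regularized maximum of
\[
3\pi|y|^2-\tfrac{5\pi}{2}|y\mp1|^2+g_r(w)\qquad\text{and}\qquad 2\pi|x|^2-C_0 .
\]
These three functions have positive definite Hessians. The regularized maximum is a convex function of its three arguments, with non-negative partial derivatives that add up to $1$. Hence $4\pi\,\mathrm{Id}-D^2h$ is positive definite.

(b) On a neighborhood of $\pm x_0$ that does not depend on $\nu$, we have $F=G_r^\pm$. This gives $F(x_0)=0$ and, by \eqref{eq-g}, the upper bound. Outside these two neighborhoods, $G_r-Q$ has a positive lower bound, and we take $\nu$ to be smaller than it. Then
\begin{equation}\label{eq-Flower}
F\ge\min\{Q,\;P+C_0-1\},
\end{equation}
and in particular $F(y,0)\ge0$.

(c) This follows from \eqref{eq-Phi} and \eqref{eq-Flower}.

(d) By \eqref{eq-Psi}, $F\circ\Psi\ge\min\{Q+2\kappa,\,P+C_0-2\}$. Hence, by \eqref{eq-Phi}, the map $\Xi:=\Psi\circ\Phi_\kappa$ satisfies $F\circ\Xi\ge\min\{P+\kappa,\,P+1\}=P+\kappa$.
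\end{proof}

\begin{rem}
The coefficient $5/2$ in $G_r^\pm$ is constrained from both sides. It has to exceed $2$ for the area estimate in Lemma~\ref{lem-finger}, and convexity requires it to be less than $3$.
\end{rem}

\section{The convex body and its symplectic balls}\label{sec-domain}

\subsection{Action-angle coordinates}
Let $S^1=\R/\Z$ act on $\C^n$ with weights $(2,3,1,\dots,1)$. The moment map is
\[
\mu(z)=\pi\bigl(2|z_1|^2+3|z_2|^2+|z_3|^2+\dots+|z_n|^2\bigr).
\]
We denote by $\T$ the $(n-2)$-torus that rotates $z_3,\dots,z_n$. Given $\eps>0$, we define coordinates $(I,\tau,y,w)\in\R\times S^1\times\C\times\C^{n-2}$ on $\{z_1\ne0\}$ by
\begin{equation}\label{eq-coord}
\begin{gathered}
\mu=2+\eps^2I,\qquad z_1=|z_1|e^{4\pi i\tau},\\
z_2=\eps ye^{6\pi i\tau},\qquad(z_3,\dots,z_n)=\eps we^{2\pi i\tau}.
\end{gathered}
\end{equation}
They are well defined up to $(\tau,x)\mapsto(\tau+\frac12,-x)$, and $S^1$ acts by translation in $\tau$. We write $\lambda_0=\frac12\sum\mathrm{Im}(\bar z_i\,dz_i)$ for the radial primitive of $\omega_0$, and $\lambda_x$ for the same form in the variable $x$. Substituting \eqref{eq-coord} gives
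\begin{equation}\label{eq-lambda}
\lambda_0=2\,d\tau+\eps^2(I\,d\tau+\lambda_x),\qquad 2\pi|z|^2=2+\eps^2\bigl(I-P(x)\bigr).
\end{equation}
In particular,
\begin{equation}\label{eq-ball}
B(c)\cap\{z_1\ne0\}=\{I\le P(x)-b\},\qquad b:=2(1-c)/\eps^2 .
\end{equation}

\subsection{The body $X$}
Fix $R\ge9$ such that the function $h$ of Proposition~\ref{prop-model} is supported in $\{|x|<R\}$. Let $\beta:\R\to[0,1]$ be smooth, equal to $0$ on $(-\infty,\frac14]$ and to $1$ on $[\frac13,\infty)$. Since $h$ is even,
\[
h_\eps(z):=\eps^2\beta(|z_1|)\,h(x)
\]
is a smooth $(S^1\times\T)$-invariant function on $\C^n$. With $z'=(z_2,\dots,z_n)$, it is supported in
\[
\mathcal T:=\{|z_1|\ge\tfrac14,\ |z'|\le R\eps\}.
\]
On $\mathcal T$, the vector $\eps x$ is obtained from $z'=O(\eps)$ by a unitary matrix that depends on $z_1$ with bounded derivatives. Hence $\eps\,Dx$ has norm at most $1+O(\eps)$, and $\eps\,D^2x=O(1)$. By Proposition~\ref{prop-model}(a), $D^2h\le(4\pi-\eta)\mathrm{Id}$ for some $\eta\in(0,1)$. The chain rule now gives, uniformly on $\C^n$,
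\begin{equation}\label{eq-hess}
h_\eps=O(\eps^2),\qquad Dh_\eps=O(\eps),\qquad D^2h_\eps\le\bigl(4\pi-\eta+O(\eps)\bigr)\mathrm{Id}.
\end{equation}

Choose $U_1,\dots,U_k\in\mathrm U(n)$ and $a>0$ such that, for $j\ne l$, every entry in the first column of $U_j^{-1}U_l$ has modulus at least $8a$. Generic matrices have this property for some $a$. Set
\[
\mathcal N:=\{z\in\C^n\mid |z_i|<a\text{ for some }i\ge3\}.
\]
If $R\eps<a$, then
\begin{equation}\label{eq-disjoint}
\mathcal T\subset\mathcal N,\qquad U_l\mathcal T\cap U_j\mathcal N=\emptyset\quad\text{for }j\ne l.
\end{equation}
We define
\[
H(z):=2\pi|z|^2-\sum_{j=1}^kh_\eps(U_j^{-1}z),\qquad X:=\{H\le2+C_0\eps^2\}.
\]
The terms of the sum have disjoint supports. By \eqref{eq-hess}, if $\eps$ is small, then $X$ is a strongly convex body, and $\partial X\to\partial B(1)$ in the $C^1$-topology as $\eps\to0$.

From now on we fix such an $\eps$. We also take it so small that $|z_1|\ge\frac13$ on $\{|z'|\le R\eps,\ \mu\ge1\}$, and that
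\begin{equation}\label{eq-deep}
U_j\bigl(\mathcal T\cap\{\mu\le\tfrac32\}\bigr)\subset\Int X\qquad\text{for all }j.
\end{equation}
By \eqref{eq-lambda}, at every $z\in\mathcal N$ with $z_1\ne0$ and $\mu(z)\ge1$,
\begin{equation}\label{eq-X}
H(U_jz)-2-C_0\eps^2=\eps^2\bigl(I-F(x)\bigr).
\end{equation}
Thus, in this region, $U_j^{-1}X$ is given by $I\le F(x)$. Consider the circle and the open neighborhood of it given by
\[
\alpha:=\{I=0,\ x=\pm x_0\},\qquad V:=\{|x|<R,\ \mu>\tfrac32,\ I>F(x)-\kappa\}.
\]
Each $U_j\alpha$ lies in $\partial X$.

\subsection{The embeddings}
Let $\Phi$ be admissible, with Hamiltonian $f_s(x)$, and let $\xi$ be a smooth function equal to $0$ on $(-\infty,1]$ and to $1$ on $[\frac32,\infty)$. The function $\eps^2\xi(\mu)f_s(x)$ extends by zero to a smooth $S^1$-invariant Hamiltonian on $\C^n$, supported in $\mathcal T$. Its flow preserves $\mu$ and is therefore complete. We denote its time-one map by $\widehat\Phi$. By \eqref{eq-lambda}, on $\{\mu\ge\frac32\}$ this map sends $(I,\pm x)$ to $(I,\pm\Phi(x))$.

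Given $c\in(\frac34,1)$, let $b$ be as in \eqref{eq-ball} and set $\delta:=b/2$. We define
\[
\Theta_S:=\prod_{j\in S}U_j\widehat\Phi_\delta U_j^{-1}\ \prod_{j\notin S}U_j\widehat\Xi\,U_j^{-1},\qquad e_S:=\Theta_S|_{B(c)} .
\]
The factors have disjoint supports by \eqref{eq-disjoint}.

\begin{lem}\label{lem-balls}
The ball $B_S=\Theta_S(B(c))$ lies in $\Int X$, and it is disjoint from $U_jV$ if $j\notin S$. Moreover, $\Theta_\emptyset(B(c'))\subset\Int X$ for every $c'<1+\kappa\eps^2/2$.
\end{lem}

\begin{proof}
Outside $\bigcup_jU_j\mathcal T$, the map $\Theta_S$ is the identity and $H=2\pi|z|^2$, which is less than $2+C_0\eps^2$ on the balls in question. Consider a point $U_jz$ with $z\in\mathcal T\cap B(c)$. If $\mu(z)\le\frac32$, then its image lies in $\Int X\smallsetminus U_jV$ by \eqref{eq-deep}. Otherwise, \eqref{eq-ball} and Proposition~\ref{prop-model} give
\[
I\le F(\Phi_\delta(x))-b/2\qquad\text{and}\qquad I\le F(\Xi(x))-\kappa-b .
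\]
By \eqref{eq-X}, this proves the first two claims. The last claim follows from the second inequality applied to $c'$, for which $b>-\kappa$.
\end{proof}

\section{The proof of our main result}\label{sec-proof}

In this section we fix an index $j$ and, after a unitary change of coordinates, assume that $U_j$ is the identity. All almost complex structures are compatible with the symplectic form. We use the basic theory of holomorphic spheres as in~\cite{MS}.

\subsection{Collapsing the circle $\alpha$}
Near $\alpha$, we use the branch of \eqref{eq-coord} on which $x$ is close to $x_0$. For small $\rho>0$, the set
\[
\mathcal U:=\Bigl\{\tfrac1\pi\bigl|I-3\pi|y-1|^2\bigr|+|y-1|^2+|w|^2\le4\rho^2\Bigr\}
\]
is a compact neighborhood of $\alpha$ contained in $V$, on which the upper bound of Proposition~\ref{prop-model}(b) holds. By this bound and \eqref{eq-X}, the compact set
\[
Z:=\mathcal U\cap\{I\ge3\pi|y-1|^2\}
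\]
meets $X$ precisely in $\alpha$. Let $D\subset\C^n$ be the open ball of radius $2\rho$, with coordinates $(\zeta,v,w)$ and center $o$, and let $\Sigma:=D\cap\{\zeta=0\}$. The formulas
\[
\zeta=|\zeta|e^{-2\pi i\tau},\qquad y=1+ve^{-6\pi i\tau},\qquad I=3\pi|v|^2-\pi|\zeta|^2
\]
define a diffeomorphism $\iota:D\smallsetminus\Sigma\to\Int\mathcal U\smallsetminus Z$. By \eqref{eq-lambda},
\begin{equation}\label{eq-iota}
\iota^*\lambda_0=2\,d\tau+\eps^2\bigl(\lambda_{(\zeta,v,w)}+\tfrac12\,d\,\mathrm{Im}\,y\bigr).
\end{equation}
Thus $\iota$ is symplectic if we endow $D$ with $\eps^2\omega_0$. We set
\[
M:=(\C^n\smallsetminus Z)\cup_\iota D .
\]
If a sequence in $D\smallsetminus\Sigma$ converges to a point of $\Sigma$, then its image under $\iota$ accumulates only on $Z$. Hence $M$ is Hausdorff. It is a non-compact symplectic manifold in which $\Sigma$ is a closed subset. It contains the compact set
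\[
\widehat X:=(X\smallsetminus\alpha)\cup\{o\}\cong X/\alpha ,
\]
and $\widehat X\cap\Sigma=\{o\}$. We regard $\Int X$ as an open subset of $M$.

The group $S^1\times\T$ acts on $M$. On $D$, the circle has weights $(-1,3,0,\dots,0)$ and $\T$ rotates the coordinates of $w$. For $i\ge3$, let $Y_i\subset M$ be the closure of the hyperplane $\{z_i=0\}$. This is a symplectic hypersurface, and $W:=Y_3\cap\dots\cap Y_n$ is a symplectic four-manifold.

We make three choices, none of which depends on $c$ or $S$.
\begin{enumerate}[label=(\roman*),leftmargin=*]
\item We fix a $\T$-invariant almost complex structure $J_*$ on $M$ that is standard on the closed ball $D'\subset D$ of radius $\rho$ about $o$.
\item The set $\widehat X\cap W$ is the quotient of a closed four-ball by a smooth circle in its boundary. It is therefore a Euclidean neighborhood retract, with $H_2(\widehat X\cap W;\Z)\cong\Z$. We fix a compact neighborhood $K$ of $\widehat X$ so small that $K\cap W$ can be deformed into $\widehat X\cap W$ within $W$, and that $K\cap\Sigma$ lies in the open ball of radius $\rho/2$ about $o$.
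\item By the monotonicity lemma, applied in small balls centered on $\partial K$, there is $\hbar>0$ such that every non-constant closed holomorphic curve through a point of $\partial K$ has area at least $\hbar$. This only requires the almost complex structure to equal $J_*$ outside $\widehat X$.
\end{enumerate}
From now on we assume that $c\in(\frac34,1)$ satisfies
\begin{equation}\label{eq-c}
2-2c<\min\{\hbar,\ \pi\eps^2\rho^2/4\}.
\end{equation}

\subsection{A sphere of small area}
Assume that $j\in S$. Let $(\widetilde M,\omega)$ be the symplectic blow-up of $M$ along $B_S$, obtained by removing the interior of the ball and collapsing the characteristic circles on its boundary. Let $E$ be the exceptional divisor. We write $\widetilde K$ and $\mathcal O$ for the blow-ups of $K$ and of $\Int X$.

By \eqref{eq-disjoint}, on $\mathcal N$ the map $\Theta_S$ equals $\widehat\Phi_\delta$, which preserves $\mathcal N$ and commutes with $S^1\times\T$. Hence $Y_i$ and $W$ have proper transforms $\widetilde Y_i$ and $\widetilde W$, and $S^1\times\T$ acts on a neighborhood of $\bigcup_i\widetilde Y_i$.

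By \eqref{eq-iota}, the integral of $\lambda_0$ over a shrinking positively oriented circle around $\Sigma$ tends to $-2$. Around $E$, it tends to $c$. By Stokes' theorem,
\begin{equation}\label{eq-area}
\omega(A')=2\,A'\cdot\Sigma-c\,A'\cdot E\qquad\text{for every }A'\in H_2(\widetilde M;\Z).
\end{equation}

\begin{lem}\label{lem-sphere}
There is an embedded symplectic sphere $C\subset\widetilde W\cap(\mathcal O\cup\{o\})$ that coincides with the $\zeta$-axis near $o$ and satisfies $C\cdot\Sigma=1$ and $C\cdot E=2$. Its normal bundle in $\widetilde W$ has degree $-1$, and so does the restriction to $C$ of the normal bundle of each $\widetilde Y_i$.
\end{lem}

\begin{proof}
We first work with the round ball $B(c)$. In its blow-up, let $p$ be the point of the exceptional divisor given by the $z_1$-axis. The functions
\[
a_1=\frac{z_2\bar z_1}{|z_1|},\qquad a_2=\sqrt{|z|^2-\frac c\pi}\;\frac{z_1}{|z_1|},\qquad a_i=\frac{z_i\bar z_1}{|z_1|}\quad(i\ge3)
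\]
are Darboux coordinates centered at $p$. In these coordinates $S^1$ has weights $(1,2,-1,\dots,-1)$, and the exceptional divisor is $\{a_2=0\}$. Consider the germ at $p$ of the invariant symplectic surface
\[
a_2=a_1^2,\qquad a_3=\dots=a_n=0 .
\]
On it, $\mu=2c+\pi|a_1|^2+2\pi|a_1|^4$. Away from $p$, it is therefore swept out by the $S^1$-orbits along a path $I\mapsto(I,y(I),0)$, defined for $I$ slightly larger than $-b$. Since it lies outside $B(c)$ and $z_2\neq0$ on it,
\begin{equation}\label{eq-path}
0<\pi|y(I)|^2<I+b .
\end{equation}

Define $y_*$ by $\Phi_\delta(y_*,0)=x_0$. Then $y_*\ne0$ because $\Phi_\delta$ is odd, and $\pi|y_*|^2\le\delta<b$ by Proposition~\ref{prop-model}(b) and (c). For each $I$, the set defined by \eqref{eq-path} is connected. Hence we may extend the path smoothly to all $I\in(-b,0)$, subject to \eqref{eq-path}, so that $y(I)=y_*$ for $I$ near $0$. The path stays in the domain of the coordinates, since $2\pi|z_1|^2>2-4\eps^2b>0$ along it.

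The orbits along this path are free, because $y(I)\ne0$. They form an embedded cylinder outside $B(c)$, on which the symplectic form is $d\mu\wedge d\tau$. We now apply $\widehat\Phi_\delta$. Since $I<0\le F(\cdot,0)$, the image lies in $\Int X$ by \eqref{eq-X}. For $I$ near $0$ it is given by $x=x_0$, that is, by $v=w=0$. Adding the points $p$ and $o$, we obtain $C$. It meets $\Sigma$ only at $o$, transversally, and it meets $E$ only at $p$, with multiplicity two.

The circle rotates $C$ with weight $1$ at $p$ and weight $-1$ at $o$. The degree of an equivariant line bundle over $C$ is therefore its weight at $p$ minus its weight at $o$. This gives $2-3=-1$ for the normal bundle in $\widetilde W$, and $-1-0=-1$ for the normal bundle of $\widetilde Y_i$.
\end{proof}

Set $A:=[C]\in H_2(\widetilde M;\Z)$. By \eqref{eq-area} and Lemma~\ref{lem-sphere},
\[
\omega(A)=2-2c,\qquad c_1(A)=2-(n-1)=3-n .
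\]
Hence the moduli space of unparametrized spheres in the class $A$ has expected dimension $2(n-3)+2c_1(A)=0$. Let $\mathcal J$ be the space of almost complex structures on $\widetilde M$ that equal $J_*$ outside a compact subset of $\mathcal O$. A holomorphic sphere in the class $A$ is simple, because $A\cdot\Sigma=1$, and it meets $E$, because $A\cdot E=2$.

\begin{lem}\label{lem-compact}
If $J\in\mathcal J$, then every $J$-holomorphic sphere in the class $A$ lies in $\widetilde K$. For a smooth path $\{J_t\}_{t\in[0,1]}$ in $\mathcal J$, the space of pairs $(t,[u])$, where $[u]$ is an unparametrized $J_t$-holomorphic sphere in the class $A$, is compact.
\end{lem}

\begin{proof}
Such a sphere meets $E$, and by (iii) and \eqref{eq-c} it cannot meet $\partial K$. This proves the first claim, and allows us to apply Gromov compactness.

Consider a limiting stable map. Near $K\cap\Sigma$, the structure $J_t$ is the standard one on $D$. Hence no non-constant component lies in $\Sigma$, and each has non-negative intersection number with $\Sigma$. Exactly one of them has intersection number $1$. Any other has intersection number $0$, so by \eqref{eq-area} its area is a positive multiple of $c$. This is impossible, since $c>2-2c$.
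\end{proof}

\begin{lem}\label{lem-unique}
There exists $J_0\in\mathcal J$ for which $C$ is the only holomorphic sphere in the class $A$, and this sphere is regular.
\end{lem}

\begin{proof}
The sphere $C$ is symplectic, is $J_*$-holomorphic near $o$, and otherwise lies in $\mathcal O$. Hence there is an almost complex structure on $\widetilde W$ that makes $C$ holomorphic and equals $J_*$ outside a compact subset of $\mathcal O\cap\widetilde W$. We extend the associated metric to $\widetilde M$, so that it is $\T$-invariant near $\bigcup_i\widetilde Y_i$ and equals the metric of $J_*$ outside a compact subset of $\mathcal O$. Let $J_0\in\mathcal J$ be obtained from this metric by polar decomposition.

Each $\widetilde Y_i$ is open in the fixed set of a circle in $\T$, and so is $J_0$-holomorphic. Along $\widetilde W$, the weight spaces of $\T$ are orthogonal both for $\omega$ and for the metric. Thus $J_0$ restricts to the chosen structure on $\widetilde W$.

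Let $u$ be a $J_0$-holomorphic sphere in the class $A$. Since $A\cdot\widetilde Y_i=-1$, positivity of intersections forces $u$ to lie in every $\widetilde Y_i$, and hence in $\widetilde K\cap\widetilde W$. A class in $H_2(\widetilde W;\Z)$ is determined by its intersection number with $E$ and its blow-down in $H_2(W;\Z)$. By (ii), the blow-downs of $[u]$ and $[C]$ are multiples of a single class. Both have intersection number $1$ with $\Sigma$, so they are equal. Thus $[u]=[C]$ in the four-manifold $\widetilde W$, where this class has square $-1$. By positivity of intersections again, $u$ parametrizes $C$.

Finally, the linearized Cauchy--Riemann operator along $C$ preserves the tangent bundles of the almost complex submanifolds
\[
C\subset\widetilde W=\bigcap_{i\ge3}\widetilde Y_i\subset\bigcap_{i\ge4}\widetilde Y_i\subset\dots\subset\widetilde M .
\]
The bundle $TC$ has degree $2$, and the successive quotients are line bundles of degree $-1$. A real linear Cauchy--Riemann operator on a line bundle of degree at least $-1$ over the sphere is surjective~\cite[Theorem C.1.10]{MS}. Hence so is the whole operator.
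\end{proof}

The following result is what we use to distinguish the balls.

\begin{prop}\label{prop-exist}
Assume \eqref{eq-c} and $j\in S$. Then for every $J\in\mathcal J$ there is a $J$-holomorphic sphere in the class $A$.
\end{prop}

\begin{proof}
Suppose that there is none for $J_1\in\mathcal J$. Then $J_1$ is regular for the class $A$, and so is $J_0$ by Lemma~\ref{lem-unique}. Join them by a path in $\mathcal J$. All spheres in the class $A$ are simple and meet $E$. Hence, after a generic perturbation of the path near $E$ with fixed endpoints, the parametrized moduli space is a one-dimensional manifold, whose boundary consists of the spheres for $J_0$ and $J_1$ (see~\cite[Chapter 3]{MS}). It is compact by Lemma~\ref{lem-compact}, and it has exactly one boundary point, which is impossible.
\end{proof}

\subsection{The proof of Theorem~\ref{thm-main}}

\begin{proof}[{\bf Proof of Theorem~\ref{thm-main}}]
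Let $X$ and $e_S$ be as in Section~\ref{sec-domain}. Choose $c_0\in(\frac34,1)$ such that \eqref{eq-c} holds for all $c\in(c_0,1)$ and for each of the $k$ choices of $j$.

(a) Suppose that $\psi:X\smallsetminus B_S\to X\smallsetminus B_{S'}$ is a symplectomorphism that is the identity near $\partial X$, with $S\ne S'$. Replacing $\psi$ by its inverse if necessary, we may choose $j\in S\smallsetminus S'$. We form $M$ for this $j$ and extend $\psi$ by the identity to a symplectomorphism $M\smallsetminus B_S\to M\smallsetminus B_{S'}$.

Since $\mathcal U\subset V$, Lemma~\ref{lem-balls} shows that $D'$ is disjoint from $B_{S'}$. Thus $\psi^{-1}(D')$ is a compact subset of $M\smallsetminus B_S=\widetilde M\smallsetminus E$. Choose $J\in\mathcal J$ that equals $\psi^*J_*$ outside a neighborhood of $E$ disjoint from this subset. By Proposition~\ref{prop-exist}, there is a $J$-holomorphic sphere $u$ in the class $A$. By Lemma~\ref{lem-compact}, it meets $\Sigma$ at a point $q\in K$. We have $\psi(q)=q$ because $q\notin\Int X$, and by (ii) the ball of radius $\rho/2$ about $q$ lies in $D'$. The part of $\psi\circ u$ in this ball is a proper holomorphic curve through $q$ for the standard complex structure. By Lelong's inequality for the form $\eps^2\omega_0$,
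\[
2-2c=\omega(A)\ge\pi\eps^2\rho^2/4,
\]
which contradicts \eqref{eq-c}.

(b) The extension of $e_\emptyset$ is provided by Lemma~\ref{lem-balls}. Conversely, let $j\in S$ and suppose that $e_S$ extends to an element of $\Emb(B(c'),X)$ with $c'>c$. The extension identifies a compact neighborhood of $E$ in $\mathcal O$ with the standard blow-up of $B(c')$ along $B(c)$. Choose $J\in\mathcal J$ that equals the standard K\"ahler structure on this neighborhood, so that $E$ and the projection to $E$ are holomorphic. Let $u$ be given by Proposition~\ref{prop-exist}. It is not contained in $E$, because it meets $\Sigma$.

On this neighborhood, away from $E$, we have $\omega=d(\pi|z|^2\gamma)$, where $\gamma:=\lambda_0/\pi|z|^2$. The form $d\gamma$ is the pullback of a Fubini--Study form on $E$, so $u^*d\gamma\ge0$. For a regular value $t\in(c,c')$ of $\pi|z|^2$ along $u$, set $\Omega_t:=u^{-1}\{\pi|z|^2\le t\}$. Since $A\cdot E=2$, Stokes' theorem gives
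\[
\int_{\partial\Omega_t}u^*\gamma=2+\int_{\Omega_t}u^*d\gamma\ge2,
\]
and therefore
\[
2-2c\ge\int_{\Omega_t}u^*\omega=t\int_{\partial\Omega_t}u^*\gamma-2c\ge2t-2c .
\]
Letting $t\to c'$, we conclude that $c'\le1$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{ABHS} A.~Abbondandolo, B.~Bramham, U.~Hryniewicz and P.~Salom\~ao, \emph{Sharp systolic inequalities for Reeb flows on the three-sphere}, Invent. Math. 211 (2018).

\bibitem{CM} J.~Chaidez and M.~Munteanu, \emph{Essential tori in spaces of symplectic embeddings}, arXiv:1903.08340.

\bibitem{CG} D.~Cristofaro-Gardiner, \emph{Symplectic embeddings from concave toric domains into convex ones}, J. Differential Geom. 112 (2019); arXiv:1409.4378.

\bibitem{De} J.-P.~Demailly, \emph{Complex Analytic and Differential Geometry}, online book, 2012.

\bibitem{Ed} O.~Edtmair, \emph{Disk-like surfaces of section and symplectic capacities}, Geom. Funct. Anal. 34 (2024).

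\bibitem{EG} Y.~Eliashberg and M.~Gromov, \emph{Convex symplectic manifolds}, Proc. Sympos. Pure Math. 52, Part 2, Amer. Math. Soc., 1991.

\bibitem{FHW} A.~Floer, H.~Hofer and K.~Wysocki, \emph{Applications of symplectic homology I}, Math. Z. 217 (1994).

\bibitem{Ga} D.~Gay, \emph{Symplectic 2-handles and transverse links}, Trans. Amer. Math. Soc. 354 (2002).

\bibitem{Gr} M.~Gromov, \emph{Pseudo holomorphic curves in symplectic manifolds}, Invent. Math. 82 (1985).

\bibitem{GU} J.~Gutt and M.~Usher, \emph{Symplectically knotted codimension-zero embeddings of domains in $\R^4$}, Duke Math. J. 168 (2019).

\bibitem{Hi} R.~Hind, \emph{Symplectic folding and nonisotopic polydisks}, Algebr. Geom. Topol. 13 (2013).

\bibitem{Le} E.~Lerman, \emph{Symplectic cuts}, Math. Res. Lett. 2 (1995).

\bibitem{Mc91} D.~McDuff, \emph{Blow ups and symplectic embeddings in dimension 4}, Topology 30 (1991).

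\bibitem{Mc09} D.~McDuff, \emph{Symplectic embeddings of 4-dimensional ellipsoids}, J. Topol. 2 (2009).

\bibitem{MP} D.~McDuff and L.~Polterovich, \emph{Symplectic packings and algebraic geometry}, Invent. Math. 115 (1994).

\bibitem{MS} D.~McDuff and D.~Salamon, \emph{$J$-holomorphic Curves and Symplectic Topology}, 2nd ed., Amer. Math. Soc., 2012.

\bibitem{MT} D.~McDuff and L.~Traynor, \emph{The 4-dimensional symplectic camel and related results}, in: Symplectic Geometry, London Math. Soc. Lecture Note Ser. 192, 1993.

\bibitem{Sc} F.~Schlenk, \emph{Symplectic embedding problems, old and new}, Bull. Amer. Math. Soc. 55 (2018).

\bibitem{Vi} C.~Viterbo, \emph{Symplectic topology as the geometry of generating functions}, Math. Ann. 292 (1992).

\bibitem{Ell} \emph{A strictly convex $C^2$ energy hypersurface in $\R^4$ without elliptic Reeb orbits}, preprint, arXiv:2612.21436.

\end{thebibliography}

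\end{document}
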